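\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\re{{\mathbb R}}
\def\ve{\varepsilon}
\def\s{{\bf s}}

\begin{document}
\title[The number of solutions of the Yamabe equation]{Exact multiplicity results for the Yamabe equation: a converse to the Morse inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed manifold of dimension $n\geq 4$ which admits a metric of positive scalar curvature. We prove that every finite sequence which satisfies Schoen's Morse inequalities is the exact count, by Morse index, of the solutions of the Yamabe equation in some conformal class on $M$. For $n\leq 24$ this determines all the possible counts in the nondegenerate case. We also prove that every positive integer is the exact number of solutions in some conformal class on $M$.
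\end{abstract}

\maketitle

\section{Introduction}
Consider a closed connected Riemannian manifold $(M^n,g)$, $n\geq 3$, with scalar curvature $\s_g$. We write
$$a_n=\frac{4(n-1)}{n-2},\qquad p=\frac{2n}{n-2},\qquad q=p-1,\qquad L_g=-a_n\Delta_g+\s_g .$$
If the Yamabe constant of the conformal class $[g]$ is not positive, the class contains exactly one unit volume metric of constant scalar curvature. If it is positive, which means that $L_g$ is positive definite, these metrics are the rescalings of $u^{p-2}g$, where $u$ runs over the positive solutions of the {\it Yamabe equation}
\begin{equation}\label{Y}
L_g u=u^{q}.
\end{equation}
They are the critical points of the Hilbert-Einstein functional ${\bf S}(\overline g)=\int_M \s_{\overline g}\,dv_{\overline g}$ on the unit volume metrics of $[g]$. A solution $u$ is {\it nondegenerate} if $L_g-qu^{q-1}$ is invertible. Its {\it Morse index}, as a critical point under the volume constraint, is one less than the number of negative eigenvalues of this operator.

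A minimizer always exists, by the work of Yamabe, Trudinger, Aubin and Schoen. The whole set of solutions is known in very few positive classes. Morio Obata \cite{Obata} proved uniqueness in the class of an Einstein metric other than the round sphere, and uniqueness persists in nearby classes \cite{LPZ2}. Osamu Kobayashi \cite{Kobayashi} and Richard Schoen \cite{Schoen1} described the solutions on $S^1\times S^{n-1}$, where (\ref{Y}) reduces to an ordinary differential equation.

Most other multiplicity results are lower bounds. Daniel Pollack \cite{Pollack} produced classes with arbitrarily many solutions on every manifold of positive scalar curvature. For Riemannian products and submersions many solutions have been found by bifurcation theory, see for instance \cite{JLX,LPZ,BP}. Jimmy Petean \cite{Petean} used Lusternik-Schnirelmann theory to find at least $Cat(M_1)+1$ solutions on a product $M_1\times M_2$ when the second factor is small and has constant positive scalar curvature. Solutions with several peaks on such products were constructed in \cite{RR,RV}. For $n\geq 25$ the set of solutions can even be noncompact in a nonround class, as shown by Simon Brendle and Fernando Marques \cite{Brendle,BM}.

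There is one general law for the number of solutions, proposed by Schoen in \cite{Schoen2}. Assume that all the solutions are nondegenerate, as happens in a generic class, and let $N_k$ be the number of those of Morse index $k$. Marcus Khuri, Marques and Schoen \cite{KMS} proved that if $n\leq 24$ there are finitely many solutions and
\begin{equation}\label{Morse}
\sum_{j=0}^k(-1)^{k-j}N_j\geq(-1)^k,\qquad k=0,1,2,\dots
\end{equation}
(See also \cite[Section 4]{BM2}. The proof uses the positive mass theorem, for which we refer to \cite{BW} in the nonspin case.) These are the Morse inequalities of a contractible space. They take no account of the topology of $M$, the maximum principle or the form of the nonlinearity, so one could expect further laws. For instance, on $S^1\times S^{n-1}$ a solution of large index always comes with many other solutions.

In this article we will prove that for $n\geq 4$ there are no further laws:

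\begin{Theorem}\label{T1}
Let $M$ be a closed connected manifold of dimension $n\geq 4$ which admits a metric of positive scalar curvature. Let $N_0,N_1,\dots$ be nonnegative integers, almost all zero, which satisfy (\ref{Morse}). Then there is a conformal class on $M$, of positive Yamabe constant, in which all the solutions of the Yamabe equation are nondegenerate and, for every $k$, exactly $N_k$ of them have Morse index $k$.
\end{Theorem}

The corresponding metrics can be taken pairwise non-isometric (Remark \ref{iso}). For $n\geq5$ the Weyl tensor of our classes vanishes nowhere, so also for $n\geq 25$ they belong to the generic case in which compactness holds \cite{LZ,Marques}. Together with \cite{KMS} we obtain:

\begin{Corollary}
Let $M$ be as in Theorem \ref{T1} and $4\leq n\leq 24$. A sequence of nonnegative integers is the count by Morse index of the solutions in a positive conformal class on $M$ without degenerate solutions if and only if it has finite support and satisfies (\ref{Morse}).
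\end{Corollary}

The inequalities (\ref{Morse}) force the total number of solutions to be odd. If one degenerate solution is allowed this restriction disappears too:

\begin{Theorem}\label{T2}
Let $M$ be as in Theorem \ref{T1}. For every integer $N\geq1$ there is a conformal class on $M$, of positive Yamabe constant, which contains exactly $N$ unit volume metrics of constant scalar curvature. If $N\geq 2$ the Morse index of one of them can be prescribed arbitrarily.
\end{Theorem}

For example, $S^4$ has a conformal class with exactly three solutions, all nondegenerate, of indices $0$, $100$ and $101$. It has another one with exactly two solutions, of indices $0$ and $100$. A common way to prove nonuniqueness is to exhibit an unstable solution and compare it with the minimizer. We see that the index alone, however large, cannot give more. Our construction does not work for $n=3$, and we do not know whether Theorem \ref{T1} holds in that dimension.

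\vspace{.4cm}

The metrics we use resemble the products of \cite{Petean}: away from a small region they fiber over $S^2$ with a small fiber $S^{n-2}$. In a product the scalar curvature of the fiber is a large potential, which makes solutions concentrate. We cancel it by twisting the product with a connection. We will show that then {\it all} the solutions of (\ref{Y}), with no assumption on their energy or symmetry, are described by the subcritical equation
\begin{equation}\label{surf}
-\Delta_\gamma v+fv=v^q\qquad\mbox{on }S^2,
\end{equation}
where the metric $\gamma$ and the function $f$ are essentially at our disposal. Equation (\ref{surf}) can in turn imitate the equation
\begin{equation}\label{graph}
\sum_{j\sim i}c_{ij}(w_i-w_j)+d_iw_i=\mu_iw_i^q
\end{equation}
on any weighted planar graph. The solutions are prescribed at this level. We start with a graph which has too many solutions and attach very light vertices, which destroy the unwanted ones.

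The passage from graphs to manifolds follows the strategy used by Yves Colin de Verdi\`ere \cite{CdV} to prescribe a finite part of the spectrum of the Laplacian. Norman Dancer \cite{Dancer} counted positive solutions of subcritical equations on domains with thin channels. Realization theorems for one-dimensional problems, in which the nonlinearity can be chosen freely, were proved by Bernold Fiedler and Carlos Rocha \cite{FR}. To exclude blow-up we will use a local estimate of YanYan Li and Lei Zhang \cite{LZ}.

In Section 2 we prove a perturbation lemma and reduce Theorems \ref{T1} and \ref{T2} to three statements. The graphs are constructed in Section 3 and the equations on $S^2$ in Section 4. In Section 5 we build the metrics on $M$, and in Section 6 we determine all their solutions.

\section{Preliminaries}

\subsection{Fixed point problems}
We will treat (\ref{Y}), (\ref{surf}) and (\ref{graph}) in the same way. Let $\Omega$ be a measure space and $G$ a compact linear operator on $L^\infty(\Omega)$. The map $T(u)=G((u^+)^q)$ is of class $C^1$, with $DT(u)h=G(q(u^+)^{q-1}h)$. Its fixed points, including $0$, will be called the {\it states} of $G$. We call $G$ a {\it problem} if $DT(u)$ has real spectrum at every state. This is automatic if $G$ is symmetric with respect to a finite measure.

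The {\it index} $i(u)$ of a state is the number of eigenvalues of $DT(u)$ greater than $1$, with algebraic multiplicity. The state is {\it nondegenerate} if $1$ is not an eigenvalue. It is a {\it fold} if $\inf u>0$, the eigenvalue $1$ is algebraically simple, and its eigenvector $\zeta$ satisfies
$$G(u^{q-2}\zeta^2)\notin {\rm Range}(I-DT(u)).$$
A problem is {\it tame} if all its states are nondegenerate, with the possible exception of one fold. A substitution $u=\omega w$, with $\omega$ bounded between positive constants, conjugates $T$ and preserves all these notions.

If $L_g$ is positive definite and $G=L_g^{-1}$, the nonzero states are the positive solutions of (\ref{Y}), and $i(u)$ is the Morse index plus one. Equations (\ref{surf}) and (\ref{graph}) define problems in the same way when their linear parts are positive definite.

To compare problems on two spaces $\Omega$ and $\tilde\Omega$ we use pairs $(\iota,E)$. Here $\iota:L^\infty(\Omega)\to L^\infty(\tilde\Omega)$ is an isometric embedding given by composition with a map $\tilde\Omega\to\Omega$, and $E$ is a linear map of norm one in the opposite direction with $E1=1$ and $E(h\,\iota v)=v\,Eh$. We say that $\tilde G$ is {\it $\delta$-close} to $G$ if $\|\tilde G-\iota GE\|\leq\delta$ for some such pair.

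\begin{Lemma}\label{pert}
Let $G$ be a tame problem with a bounded set of states and let $C>0$. Then $G$ has finitely many states, and for every small $r>0$ there is $\delta>0$ with the following property. If a problem $\tilde G$ is $\delta$-close to $G$ and all its states have norm at most $C$, then each of them is within distance $r$ of $\iota u$ for some state $u$ of $G$. Moreover, the states of $\tilde G$ within distance $r$ of $\iota u$ are:

(a) exactly one, nondegenerate and of index $i(u)$, if $u$ is nondegenerate;

(b) none, or two nondegenerate ones, or one fold of index $i(u)$, if $u$ is a fold.
\end{Lemma}

\begin{proof}
The arguments are standard, but we must check that the constants do not depend on $\tilde\Omega$. Let $\tilde T$ be the map associated to $\tilde G$. If $\tilde u$ is a state of $\tilde G$ and $v=GE((\tilde u^+)^q)$, then $\|\tilde u-\iota v\|\leq\delta C^q$ and therefore $\|v-Tv\|=O(\delta)$. Since $T$ is compact, the distance from $v$ to the set of states of $G$ tends to $0$ with $\delta$.

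Let $u$ be a state of $G$. If $\|w-\iota u\|\leq r$, then $D\tilde T(w)-\iota\,DT(u)E$ has arbitrarily small norm when $r$ and $\delta$ are small. In the splitting $L^\infty(\tilde\Omega)=\iota L^\infty(\Omega)\oplus\ker E$, whose projections have norm at most $2$, the operator $\iota\,DT(u)E$ is $DT(u)\oplus0$. So its resolvent is bounded independently of $\tilde\Omega$ on any contour which avoids $0$ and the spectrum of $DT(u)$. The corresponding spectral projections keep their rank when we pass to $D\tilde T(w)$. Since $\tilde T(\iota u)-\iota u=O(\delta)$, the contraction principle gives (a).

Now let $u$ be a fold and let $\Pi$ be the spectral projection of $\iota\,DT(u)E$ onto $\re\,\iota\zeta$. As $\inf u>0$, the map $\tilde T$ is smooth near $\iota u$, with uniform bounds. For $s$ in a fixed interval $[-s_0,s_0]$ the implicit function theorem gives a unique small $h(s)\in\ker\Pi$ such that $w(s)=\iota u+s\,\iota\zeta+h(s)$ satisfies
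$$w(s)-\tilde T(w(s))=\tilde\Gamma(s)\,\iota\zeta$$
for some number $\tilde\Gamma(s)$. If $\tilde G=\iota GE$, then $w(s)$ lies in the range of $\iota$ and $\tilde\Gamma$ is the function $\Gamma$ obtained in the same way from $G$. In general $\|\tilde\Gamma-\Gamma\|_{C^2}=O(\delta)$. The fold condition says that $\Gamma(0)=\Gamma'(0)=0\neq\Gamma''(0)$. So for $s_0$ and then $\delta$ small, $\tilde\Gamma''$ has a fixed sign, which is also the sign of $\tilde\Gamma(\pm s_0)$. Thus $\tilde\Gamma$ has no zeros, two simple zeros or one double zero. Differentiating the displayed equation, we see that simple zeros are nondegenerate states and that a double zero is a fold. In the last case the only eigenvalue near $1$ is $1$ itself, so the index is $i(u)$. This proves (b).

Taking $\tilde G=G$ we see that the states of $G$ are isolated. They form a compact set, so there are finitely many.
\end{proof}

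\begin{Definition}
Let $Q(t)$ be a polynomial with nonnegative integer coefficients and $k\geq0$. A norm continuous path of problems $G_\tau$, $\tau\in[0,1]$, has {\rm type $(Q,k)$} if its states are uniformly bounded, every $G_\tau$ is tame, every fold has index $k+1$, there are no folds for $\tau=0,1$, and the sum of $t^{i(u)}$ over all the states equals
$$(1+t)\big(1+tQ(t)+t^{k+1}\big)\ \mbox{ for }\tau=0,\qquad (1+t)\big(1+tQ(t)\big)\ \mbox{ for }\tau=1 .$$
\end{Definition}

From Lemma \ref{pert} and the compactness of $[0,1]$ we deduce:

\begin{Corollary}\label{path}
Let $G_\tau$ have type $(Q,k)$ and let $C>0$. There is $\delta>0$ such that a norm continuous path of problems $\tilde G_\tau$ has type $(Q,k)$ whenever its states have norm at most $C$ and $\tilde G_\tau$ is $\delta$-close to $G_\tau$ for every $\tau$.
\end{Corollary}

The bound on the states will often come from the following argument, which is in the spirit of \cite{BT}.

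\begin{Lemma}\label{bound}
Suppose that $G$ preserves positivity and is symmetric with respect to a measure $\mu$, with $\mu(\Omega)\leq C$ and $G1\geq1/C$. Then the states of $G$ are bounded in $L^q(\mu)$ in terms of $C$. If also $\|G\|_{L^{p/q}(\mu)\to L^\infty}\leq C$, then they are bounded in $L^\infty$ in terms of $C$.
\end{Lemma}

\begin{proof}
A state is nonnegative and satisfies $\int u^q\,G1\,d\mu=\int u\,d\mu$. H\"older's inequality gives the first bound. Under the second hypothesis $\|G\|_{L^1\to L^p}\leq C$ by duality. Then $\|u\|_p\leq C\|u\|_q^q$ and $\|u\|_\infty\leq C\|u\|_p^q$.
\end{proof}

\subsection{The structure of the proof of Theorems \ref{T1} and \ref{T2}}
Fix $n\geq4$, $Q$ and $k$. We will prove the following three statements, each of the last two from the previous one.

\begin{Theorem}\label{TG}
There is a finite connected planar graph, with positive weights $c_{ij},d_i,\mu_i$ depending smoothly on $\tau\in[0,1]$, for which (\ref{graph}) is a path of type $(Q,k)$.
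\end{Theorem}

\begin{Theorem}\label{TS}
There are metrics $\gamma$ and functions $f$ on $S^2$, depending smoothly on $\tau\in[0,1]$, such that $-\Delta_\gamma+f$ is positive definite and (\ref{surf}) is a path of type $(Q,k)$. On a fixed neighborhood of a point $x_0$ the metric $\gamma$ is flat and independent of $\tau$, and $f=0$.
\end{Theorem}

\begin{Theorem}\label{TM}
Let $M$ be as in Theorem \ref{T1}. There is a smooth path of metrics $g_\tau$ on $M$, of positive Yamabe constant, for which (\ref{Y}) is a path of type $(Q,k)$.
\end{Theorem}

Let us see how the main results follow from Theorem \ref{TM}. Given a sequence as in Theorem \ref{T1}, let $Q_k\geq0$ be the difference between the two sides of (\ref{Morse}). Then $N_0=1+Q_0$ and $N_k=Q_k+Q_{k-1}$ for $k\geq1$. So $Q(t)=\sum Q_kt^k$ is a polynomial and
$$(1+t)(1+tQ(t))=1+\sum_kN_kt^{k+1}.$$
The first term on the right accounts for the zero state. Therefore the class $[g_1]$ proves Theorem \ref{T1}. It has $2Q(1)+1$ solutions, so we also obtain Theorem \ref{T2} for odd $N$.

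If $N$ is even, take $Q$ with $2Q(1)+2=N$, let $k$ be the prescribed index, and let $\nu(\tau)$ be the number of solutions for $g_\tau$. Then $\nu(0)=N+1$ and $\nu(1)=N-1$. By Lemma \ref{pert}, $|\nu(\tau)-\nu(\tau_0)|\leq1$ for $\tau$ near any given $\tau_0$. If $\nu$ omitted the value $N$, the sets $\{\nu>N\}$ and $\{\nu<N\}$ would be open and would disconnect $[0,1]$. So $\nu(\tau)=N$ for some $\tau$. The same lemma shows that the parity of the number of nondegenerate solutions is locally constant, so this number is always odd. Hence one of the $N$ solutions is a fold, and its Morse index is $k$. This proves Theorem \ref{T2}.

\section{Prescribing the solutions on a planar graph}

By a {\it network} we mean a square matrix $B$ with nonnegative entries, zero diagonal and spectral radius less than $1$. Its indices are called vertices. The states of $G=(I-B)^{-1}$ are the solutions of
$$u_i-(u_i^+)^q=\sum_jB_{ij}u_j .$$
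Since $G$ has nonnegative entries we have $u\geq0$, and then the equation gives $u\leq1$. So for networks the bound required in Lemma \ref{pert} always holds.

The network is {\it reversible} if $m_iB_{ij}=m_jB_{ji}$ for some positive masses $m_i$. Its graph then has an edge between $i$ and $j$ when $B_{ij}>0$. If the graph is connected, every nonzero state is positive. All our networks will be block triangular with reversible diagonal blocks. Then $DT(u)$ is block triangular too. Its spectrum is real, and the index is the sum of the contributions of the blocks.

Let $x=x(u)$ be a linear function with nonnegative coefficients. {\it Adding a fuse with input $x$} means adding a vertex whose value, written as $q^{-1/(q-1)}y$, satisfies
$$qy-y^q=(q-1)\,x ,$$
while the equations of the old vertices are left unchanged. The result is again a network. We call $y$ the {\it output} of the fuse.

\begin{Lemma}\label{fuse}
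Let $u$ be a nondegenerate state of the old network. If $x(u)>1$, it does not extend to a state of the new one. If $x(u)<1$, it has exactly two extensions, both nondegenerate: a {\rm low} one of index $i(u)$, with output $y=\psi(x)<1$, and a {\rm high} one of index $i(u)+1$, with $y>1$. If $x(u)=1$ and $u$ is positive, its only extension is a fold of index $i(u)$. The iterates $\psi^l(x)$ tend to $0$ for every $x\in[0,1)$, and $\psi(0)=0$.
\end{Lemma}

\begin{proof}
The function $qy-y^q$ increases from $0$ to $q-1$ on $[0,1]$ and then decreases to $-\infty$. The new diagonal entry of $DT$ is $y^{q-1}$. This gives the number of extensions and their indices. If $y=1$ the eigenvalue $1$ is simple, and its eigenvector $\zeta$ is the indicator function of the new vertex. Since $G\zeta=\zeta$, the vector in the fold condition is a nonzero multiple of $\zeta$, which is not in the range of $I-DT$. Finally, $qx-x^q>(q-1)x$ for $0<x<1$, so $\psi(x)<x$ there. As $\psi$ is continuous, its iterates tend to $0$.
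\end{proof}

A fuse removes the states with a large input but doubles the others. We will use long chains of fuses to remove states, and then one last fuse to remove the duplicates created by the chains.

\begin{proof}[Proof of Theorem \ref{TG}]
Write $Q(t)=t^{k_1}+\dots+t^{k_r}$, with $r\geq0$, and put $k_0=k$.

{\it Step 1: states of given index.} For $s=0,\dots,r$ let $H_s$ be a path with $k_s+1$ vertices, with $B_{ij}=\sigma$ for adjacent vertices. For $\sigma=0$ the states are the vectors with entries $0$ and $1$. They are nondegenerate, and the index is the number of ones. By Lemma \ref{pert} we can fix $\sigma>0$ so that $H_s$ has finitely many states, all nondegenerate, and one of them, $u^s$, has index $k_s+1$.

If $u$ is any other nonzero state of $H_s$, the symmetry of $B$ gives
$$\sum_iu_iu^s_i\big(u_i^{q-1}-(u^s_i)^{q-1}\big)=0 .$$
Both states are positive, so $u_i>u^s_i$ for some $i$. We can therefore fix $\theta>1$ such that, for every $s$, each state of $H_s$ other than $0$ and $u^s$ satisfies $u_i>\theta u_i^s$ for some $i$.

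{\it Step 2: chains of fuses.} Take the disjoint union of the $H_s$ and let $v$ be its number of vertices. Choose $l\geq1$ with $v\,\psi^l(1/\theta)<1/6$. To each vertex $i$ of each $H_s$ attach a chain of $l$ fuses. The first one has input $u_i/(\theta u_i^s)$, and each of the others has as input the output of the preceding one.

Lemma \ref{fuse} gives all the states of this network, and shows that they are nondegenerate. On each $H_s$ a state must be $0$ or $u^s$, since otherwise some first fuse has input greater than $1$. For the same reason every fuse which is not the last of its chain must be low. Each last fuse is either low, with output at most $\psi^l(1/\theta)$, or high, with output greater than $1$.

Let $w^s$ be the state which equals $u^s$ on $H_s$, vanishes on the other paths and has all fuses low. Its index is $k_s+1$. Pick a vertex $e_s$ in each $H_s$ and consider the linear function
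$$x_\tau(u)=\sum_{\rm last\ fuses}y\ +\ \frac23\sum_{s=0}^r\frac{u_{e_s}}{u^s_{e_s}}\ +\ \frac{2\tau}3\,\frac{u_{e_0}}{u^0_{e_0}} .$$
A nonzero state different from all the $w^s$ has a high last fuse, or is nonzero on two of the paths. Therefore, for all $\tau\in[0,1]$,
\begin{equation}\label{select}
\begin{array}{c}
x_0(w^0)<1<x_1(w^0),\qquad x_\tau(w^s)<1\ \mbox{ for }s\geq1,\\[3pt]
x_\tau(u)>1\ \mbox{ for every other nonzero state }u .
\end{array}
\end{equation}

{\it Step 3: a reversible tree.} Let $\eta>0$ be small. For $s=1,\dots,r$ join $e_{s-1}$ and $e_s$ by setting both corresponding entries of $B$ equal to $\eta$. Whenever a fuse $j$ takes its input from the vertex $i$, put $B_{ij}=\eta B_{ji}$. The new network is reversible, with mass $1$ on the paths and mass $\eta^{l'}$ at the $l'$-th fuse of each chain. Its graph is a tree. By Lemma \ref{pert}, for $\eta$ small its states correspond one to one to the previous ones. They are nondegenerate, have the same indices and still satisfy (\ref{select}). The nonzero ones are now positive.

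{\it Step 4: the last fuse.} Add to this tree a fuse with input $x_\tau$. By Lemma \ref{fuse} and (\ref{select}), the zero state gives two states, of indices $0$ and $1$, and each $w^s$ with $s\geq1$ gives two states, of indices $k_s+1$ and $k_s+2$. As $\tau$ increases, $w^0$ gives first two states of indices $k+1$ and $k+2$, then a fold of index $k+1$, and then nothing. There are no other states. So we have a path of type $(Q,k)$.

Give the new vertex $z$ a small mass $\eta'$ and put $B_{iz}=\eta'B_{zi}/m_i$. The network becomes reversible, and by Corollary \ref{path} the type does not change. Its graph is connected and independent of $\tau$. It is planar, because a tree can be drawn in a disc with all its vertices on the boundary circle, and $z$ can be placed outside.

Finally let $\omega=(I-B)^{-1}1>0$. The substitution $u=\omega w$ gives (\ref{graph}) with $c_{ij}=m_iB_{ij}\omega_i\omega_j$, $d_i=m_i\omega_i$ and $\mu_i=m_i\omega_i^p$.
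\end{proof}

\section{From planar graphs to the $2$-sphere}

In this section we prove Theorem \ref{TS}. Take the weighted graph of Theorem \ref{TG}. Let $A$ be the matrix of the quadratic form
$$\langle Aw,w\rangle=\sum_{\rm edges}c_{ij}(w_i-w_j)^2+\sum_id_iw_i^2 ,$$
so that the problem associated to (\ref{graph}) is $G=A^{-1}{\rm diag}(\mu_i)$.

Draw the graph in $S^2$. Thicken the vertices to disjoint smooth closed discs $D_i$ and the edges to disjoint closed squares $S_{ij}$. The square $S_{ij}$ meets the discs exactly in two opposite sides, contained in $\partial D_i$ and $\partial D_j$. Pick a point $x_0$ outside the discs and the squares. Fix a smooth metric $\gamma_0$, with area element $dA_0$, which is flat near $x_0$ and makes each square isometric to $[0,1]^2$. Fix smooth functions $\chi_i\geq0$ of integral $1$, supported in the interior of $D_i$.

For small $\sigma>0$ let $\xi_i,\xi_{ij}:S^2\to[0,1]$ be smooth functions which equal $1$ on $D_i$ and $S_{ij}$ respectively, and are supported in the $\sigma^2$-neighborhoods of these sets. Define
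$$\rho=\sigma+\sum_{\rm edges}c_{ij}\xi_{ij}+\sigma^{-1}\sum_i\xi_i,\qquad d=\sum_id_i\chi_i,\qquad m=\sum_i\mu_i\chi_i ,$$
and let ${\mathcal L}w=-{\rm div}(\rho\nabla w)+d\,w$. This operator is positive definite. On $\tilde\Omega=\{m>0\}$, with the measure $\mu=m\,dA_0$, consider the symmetric operator $G^\sigma h={\mathcal L}^{-1}(mh)$. Let $\iota$ be induced by the map which sends $\{\chi_i>0\}$ to the vertex $i$, and let $(Eh)_i=\int\chi_ih\,dA_0$.

\begin{Lemma}\label{discs}
As $\sigma\to0$, $\|G^\sigma-\iota GE\|_{L^{p/q}(\mu)\to L^\infty(\mu)}\to0$ uniformly in $\tau$.
\end{Lemma}

\begin{proof}
Consider any sequence of data $(\sigma,\tau,h)$ with $\sigma\to0$ and $\|h\|_{L^{p/q}(\mu)}\leq1$. We can assume that $\tau$ converges and that $Eh$ converges to a vector $\overline h$. Let $w={\mathcal L}^{-1}(mh)$ and ${\mathcal E}(w)=\int(\rho|\nabla w|^2+d\,w^2)\,dA_0$. By the Poincar\'e and Sobolev inequalities on the discs,
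$$c\sum_i\|w\|^2_{H^1(D_i)}\leq{\mathcal E}(w)=\int mhw\,dA_0\leq C\sum_i\|w\|_{H^1(D_i)} .$$
So ${\mathcal E}(w)\leq C$ and $\int_{D_i}|\nabla w|^2\leq C\sigma$. Along a subsequence, $w$ converges in $H^1(D_i)$ to a constant $\overline w_i$. On a fixed neighborhood of the support of $\chi_i$ the function $\rho$ is the constant $\sigma+\sigma^{-1}$, so $\Delta w\to0$ in $L^{p/q}$ there. Since $p/q>1$ and the dimension is $2$, interior estimates show that $w\to\overline w_i$ uniformly on the support of $\chi_i$.

It remains to see that $\overline w=G\overline h$. The function $w$ minimizes $\frac12{\mathcal E}(w)-\int mhw$. The integral $\int_{S_{ij}}|\nabla w|^2$ is at least the square of the difference of the means of $w$ on the two sides which lie on the discs. These means tend to $\overline w_i$ and $\overline w_j$, so $\liminf{\mathcal E}(w)\geq\langle A\overline w,\overline w\rangle$. On the other hand, any vector $z$ extends to a Lipschitz function on $S^2$ which equals $z_i$ on $D_i$ and is affine on the squares, and the energy ${\mathcal E}$ of this fixed function tends to $\langle Az,z\rangle$. Therefore $\overline w$ minimizes $\frac12\langle Az,z\rangle-\sum\mu_i\overline h_iz_i$, which means that $\overline w=G\overline h$.
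\end{proof}

Since $G1>0$, Lemmas \ref{discs} and \ref{bound} bound the states of $G^\sigma$ uniformly for small $\sigma$. By Corollary \ref{path} we can fix $\sigma$ so that $G^\sigma$ is a path of type $(Q,k)$.

For $\delta\in[0,1]$ consider now the operator $h\mapsto{\mathcal L}^{-1}((m+\delta)h)$ on $L^\infty(S^2)$. For $\delta=0$ it factors through the restriction to $\tilde\Omega$. Restriction identifies its states with those of $G^\sigma$, and it identifies the generalized eigenspaces of the nonzero eigenvalues of the linearizations. Nonzero states are positive by the maximum principle, and for both problems the last condition in the definition of a fold reads $\int w^{q-2}\zeta^3d\mu\neq0$. So for $\delta=0$ we have a path of type $(Q,k)$.

The operators are norm continuous in $\delta$. Since ${\mathcal L}^{-1}$ maps $L^{p/q}(dA_0)$ to $L^\infty$, Lemma \ref{bound} applies with the measure $(m+\delta)dA_0$ and a constant independent of $\delta$ and $\tau$. By Corollary \ref{path} we can fix $\delta>0$ so that the equations ${\mathcal L}w=(m+\delta)w^q$ form a path of type $(Q,k)$. Put
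$$v=\rho^{1/2}w,\quad\lambda=(m+\delta)\rho^{-p/2},\quad\gamma=\lambda\gamma_0,\quad f=\lambda^{-1}\big(\rho^{-1/2}\Delta_{\gamma_0}\rho^{1/2}+d/\rho\big).$$
The equation becomes (\ref{surf}), and $-\Delta_\gamma+f$ is positive definite. Near $x_0$ we have $\rho=\sigma$ and $m=d=0$. So there $\gamma$ is flat and independent of $\tau$, and $f=0$. This proves Theorem \ref{TS}.

\section{Almost scalar flat metrics on $M$}

\subsection{Twisted products}
Let $F=S^{n-2}$ be the unit sphere, with volume element $dy$ and scalar curvature $\s_F\geq2$. Let $R_\theta$ be the rotation by the angle $\theta$ in the first two coordinates and $K$ the Killing field which generates it. Let $(\Sigma,\gamma)$ be an oriented surface and $\alpha$ a $1$-form on it, and write $d\alpha=b\,dA_\gamma$. The {\it twisted product} is the metric
$$g=\gamma+|dy+\alpha K|_F^2$$
on $\Sigma\times F$. Its volume element is $dA_\gamma\,dy$. The map $(x,y)\mapsto(x,R_{\vartheta(x)}y)$ changes $\alpha$ by $d\vartheta$, so locally $g$ depends only on $\gamma$ and $b$. The projection to $\Sigma$ is a Riemannian submersion with totally geodesic fibers, and the horizontal lift of a vector $e$ is $e-\alpha(e)K$. O'Neill's formulas \cite[Chapter 9]{Besse} give
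$$\s_g=\s_\gamma+\s_F-\tfrac12b^2|K|^2 .$$

The first eigenvalue of $-a_n\Delta_F+\s_F-\frac12b^2|K|^2$ on $F$ is positive for $b=0$ and tends to $-\infty$ as $b\to\infty$. Let $b_0>0$ be the value at which it vanishes, and let $\phi>0$ be the first eigenfunction, normalized by $\int_F\phi^p\,dy=1$. It is invariant under the rotations $R_\theta$. As a function on a twisted product its horizontal derivatives vanish, and
\begin{equation}\label{Lphi}
L_g\phi=\big(\s_\gamma+\tfrac12(b_0^2-b^2)|K|^2\big)\phi .
\end{equation}
If $\gamma$ is flat, integration by parts on a fiber gives, for any function $u$,
\begin{equation}\label{fiber}
\int_F\big(a_n|\nabla u|^2+\s_gu^2\big)dy=\int_F\big(a_n\phi^2|\nabla(u/\phi)|^2+\tfrac12(b_0^2-b^2)|K|^2u^2\big)dy .
\end{equation}

Let $Z$ be the twisted product over the Euclidean plane with $\alpha=\frac12b_0r^2d\theta$ in polar coordinates, so that $b=b_0$. Translations lift to isometries of $Z$, so $Z$ has bounded geometry. By (\ref{Lphi}), it is conformal to a scalar flat metric.

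\begin{Lemma}\label{Weyl}
If $n\geq5$ the Weyl tensor of $Z$ vanishes nowhere.
\end{Lemma}

\begin{proof}
Let $e_1,e_2$ be horizontal and $U_1,U_2$ vertical orthonormal vectors. At a zero of the Weyl tensor the sectional curvatures satisfy $\sec(e_1,e_2)+\sec(U_1,U_2)=\sec(e_1,U_1)+\sec(e_2,U_2)$. By O'Neill's formulas this means
$$1-\tfrac34b_0^2|K|^2=\tfrac14b_0^2\big(\langle K,U_1\rangle^2+\langle K,U_2\rangle^2\big).$$
Since $\dim F\geq3$, the right hand side takes both values $0$ and $\frac14b_0^2|K|^2$. So $K=0$ at the point, and the equation reads $1=0$.
\end{proof}

\subsection{A piece which carries the topology of $M$}
We will insert the topology of $M$ in a compact part of $Z$ and tune the metric there so that the conformal Laplacian still has a bounded positive solution. The tuning is a familiar device in the criticality theory of Schr\"odinger operators, see \cite{Pinchover}.

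\begin{Proposition}\label{plug}
Let $M$ be as in Theorem \ref{T1}. There is a complete Riemannian manifold $X$, the union of a compact piece $P$ and the part $\{r\geq r_0\}$ of $Z$, such that:

(a) $P$ is diffeomorphic to $(S^1\times B^{n-1})\#M$ by a map which is the identity on the boundary $S^1\times F$;

(b) there is a positive function $\Phi$ on $X$ with $L_X\Phi=0$, and on the end the quotient $w=\Phi/\phi$ satisfies $w-1=O(r^{-1})$ and $|\nabla^jw|=O(r^{-2})$ for all $j\geq1$;

(c) if $n\geq5$ the Weyl tensor of $X$ vanishes nowhere.
\end{Proposition}

\begin{proof}
Since $n-1\geq3$, the ball $B^{n-1}$ has a metric of positive scalar curvature which is a cylinder over $F$ near the boundary. Multiply it by a circle of radius $2$ and take an interior connected sum with $M$, keeping the scalar curvature positive \cite{GL}. Attach to the boundary the product of $F$ with a half-cylinder with metric $ds^2+\xi(s)^2d\theta^2$, where $\xi=2$ near $s=0$, $0\leq\xi''\leq1$, and $\xi'=1$ for large $s$. There the scalar curvature is $\s_F-2\xi''/\xi\geq1$. We obtain a manifold of positive scalar curvature whose end is the product of $F$ with a region $\{r\geq r_1\}$ of the plane.

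Twist this end by $\alpha=(\int_{r_1}^rb(s)s\,ds)\,d\theta$, where $0\leq b\leq b_0$, $b=0$ near $r_1$ and $b=b_0$ for large $r$. Then $\alpha=(\frac12b_0r^2-c)\,d\theta$ for large $r$. By moving the transition of $b$ outwards we can make $c$ an even integer. The rotation $R_{c\theta}$ then identifies a neighborhood of infinity with that of $Z$. The loop $\theta\mapsto R_{c\theta}$ is contractible in $SO(n-1)$, so (a) holds for any $r_0$ beyond the transition. Fix such an $r_0$ and call the metric $g^0$.

For a metric $g$ which differs from $g^0$ only on a compact subset of the interior of $P$, let $\lambda(g)$ be the infimum of
$$\int_P\big(a_n|\nabla u|^2+\s_gu^2\big)dv_g+a_n\int_{X-P}\phi^2|\nabla(u/\phi)|^2dv_g$$
over $u\in H^1_{loc}(X)$ with $\int_Pu^2dv_g=1$. It is continuous in $g$ for the $C^2$ topology. A minimizing sequence is bounded in $H^1_{loc}$, so there is a nonnegative minimizer $u$. By (\ref{fiber}), $L_gu$ equals $\lambda(g)u$ on $P$ and $0$ outside $P$, in the weak sense on $X$. Hence $u>0$.

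We have $\lambda(g^0)>0$: the region $\{r\geq r_1\}$ contributes a nonnegative amount by (\ref{fiber}), and on the rest the scalar curvature is positive. Now replace $\alpha$ by $\alpha+\sigma\alpha'$, where $\alpha'$ has compact support in $\{r_1<r<r_0\}$ and $d\alpha'\neq0$, and call the metric $g^\sigma$. Testing with a fixed function on the base we see that $\lambda(g^{\sigma_1})<0$ for some large $\sigma_1$.

If $n\geq5$ we perturb the path $g^\sigma$, $\sigma\in[0,\sigma_1]$, slightly in the interior of $P$ so that the Weyl tensor never vanishes. This is possible by Lemma \ref{Weyl} and the jet transversality theorem, because the $2$-jets of metrics with zero Weyl tensor form a submanifold of codimension $n(n+1)(n+2)(n-3)/12>n+1$. In every dimension we then give $X$ a metric of the path with $\lambda=0$, and let $\Phi$ be the minimizer. Then $L_X\Phi=0$.

It remains to study $w=\Phi/\phi$ on the end. It has finite Dirichlet integral and satisfies
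$$\sum_{i=1}^2(\partial_i-\alpha_iK)^2w+\phi^{-2}{\rm div}_F(\phi^2\nabla_Fw)=0 .$$
Averaging over the fibers with the weight $\phi^2$ turns $\partial_i-\alpha_iK$ into $\partial_i$. So the average $\overline w$ is a positive harmonic function on $\{r>r_0\}$ with finite Dirichlet integral. Its Fourier expansion shows that it tends to a positive constant, which we normalize to be $1$, that $\overline w-1=O(r^{-1})$, and that its derivatives are $O(r^{-2})$.

The difference $w-\overline w$ satisfies the same equation and has zero averages. By the Poincar\'e inequality on $F$, the function $e=\int_F(w-\overline w)^2\phi^2dy$ is integrable on $\{r>r_0\}$, and for some $c>0$
$$\Delta e\geq2\int_F|\nabla_Fw|^2\phi^2dy\geq c^2e .$$
Being subharmonic and integrable, $e$ tends to $0$ at infinity. The maximum principle then gives $e\leq C\exp(-cr)$. By interior estimates $w-\overline w$ and all its derivatives decay exponentially. This proves (b).
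\end{proof}

\subsection{The metrics on $M$}
Let $\gamma$ and $f$ be given by Theorem \ref{TS}. Fix a closed disc $D$ centered at $x_0$, inside the neighborhood where $\gamma$ is flat and $f=0$. Put
$$\kappa=\int_F\phi^2dy,\qquad\beta=\frac{\kappa\,(\s_\gamma-a_nf)}{b_0\int_F|K|^2\phi^2dy}.$$
The function $\beta$ vanishes on $D$. We take as base $(S^2,\ve^{-2}\gamma)$, with $b=b_0+\ve^2\beta$. For a large integer $j$ we determine $\ve=\ve(j,\tau)$ by
$$\int_{S^2}b\,dA_{\ve^{-2}\gamma}=\ve^{-2}b_0\,{\rm Area}(\gamma)+\int_{S^2}\beta\,dA_\gamma=4\pi j .$$
Then $\ve$ is smooth in $\tau$ and tends to $0$ uniformly as $j\to\infty$. From now on all constants are independent of $j$ and $\tau$.

Let $(r,\theta)$ be polar coordinates on $D$ for the metric $\ve^{-2}\gamma$. On $S^2-\{x_0\}$ the form $b\,dA_{\ve^{-2}\gamma}$ has a primitive $\alpha$, smooth in $\tau$, which equals $(\frac12b_0r^2-2j)\,d\theta$ on $D-\{x_0\}$. Over this punctured disc the rotation $R_{2j\theta}$ identifies the twisted product with a part of $Z$. We remove the part over the disc $D_\ve=\{r<r_0\}$ and glue in $P$. The gluing map is isotopic to the identity, so the resulting manifold is
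$$(B^2\times S^{n-2})\cup\big((S^1\times B^{n-1})\#M\big)=S^n\#M=M .$$
Call the metric $g_\ve$. For fixed $j$ the construction is smooth in $\tau$, so we can regard it as a smooth path of metrics on $M$.

Fix a smooth function $\chi:S^2\to[0,1]$, supported in the interior of $D$ and equal to $1$ near $x_0$. Let $\Phi_\ve=\Phi$ on $P$ and $\Phi_\ve=(1+\chi\,(w-1))\phi$ on $M-P$. Our metric is
$$\hat g=\Phi_\ve^{p-2}g_\ve .$$
The geometry of $P$ is fixed, and outside $P$ the metric $g_\ve$ is locally $C^\infty$-close to that of $Z$. The function $\log\Phi_\ve$ is bounded with all its derivatives. So the metrics $\hat g$ have uniformly bounded geometry: the injectivity radius is bounded below, and the curvature and each of its derivatives are bounded. If $n\geq5$ we also have $|W_{\hat g}|\geq c>0$.

Write $\s_{\hat g}=\Phi_\ve^{-q}L_{g_\ve}\Phi_\ve=a_n\kappa\ve^2V_\ve$. On $P$ and over $D$, the function $L_{g_\ve}\Phi_\ve$ vanishes except on the support of $\nabla\chi$. There $r$ is of order $1/\ve$, and by Proposition \ref{plug}
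$$L_{g_\ve}\Phi_\ve=-a_n\phi\,\big(2\langle\nabla\chi,\nabla w\rangle+(w-1)\Delta\chi\big)=O(\ve^3).$$
Over $S^2-D$ we use (\ref{Lphi}). Altogether $V_\ve=V+O(\ve)$, where $V=0$ on $P$, and outside $P$
\begin{equation}\label{V}
V=\frac{\phi^{2-p}}{a_n\kappa}\big(\s_\gamma-b_0\beta|K|^2\big),\qquad\int_FV\phi^p\,dy=f .
\end{equation}

\section{The limit $\ve\to0$ and the proof of Theorem \ref{TM}}

Consider the operator and the measure
$$H_\ve=\frac{1}{a_n\kappa\ve^2}L_{\hat g}=-\frac1{\kappa\ve^2}\Delta_{\hat g}+V_\ve,\qquad\mu_\ve=\ve^2dv_{\hat g}.$$
After multiplying the unknown by a constant, the Yamabe equation of $\hat g$ is $H_\ve v=v^q$. We have $\mu_\ve(P)=O(\ve^2)$, and $\mu_\ve=\Phi_\ve^p\,dA_\gamma\,dy$ outside $P$.

Let $\pi:M\to S^2$ be the bundle projection outside $P$. On $P$ let it be any measurable map to $D_\ve$ which takes $\mu_\ve$ to a constant multiple of the area; it exists because both are nonatomic standard measure spaces. Let $\iota v=v\circ\pi$, and let $E$ be the conditional expectation with respect to $\pi$ and $\mu_\ve$. Outside $D_\ve$ it is the average over the fibers with the weight $\Phi_\ve^p$. We will compare $H_\ve^{-1}$ with $G=(-\Delta_\gamma+f)^{-1}$.

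\subsection{Linear estimates}
Fix a constant $\Lambda>\sup|V_\ve|$. Let ${\mathcal R}=(-(\kappa\ve^2)^{-1}\Delta_{\hat g}+\Lambda)^{-1}$, and let ${\mathcal R}(x,y)$ be its kernel with respect to $\mu_\ve$. We write $d=d(x,y)$ for the distance of $\hat g$ and
$$\ell(x,y)=1+\big|\log\big(\ve(1+d)\big)\big| .$$

\begin{Lemma}\label{kernel}
There are positive constants $c$, $C$, $C_r$ and $\vartheta<1$ such that:

(a) $0<{\mathcal R}(x,y)\leq C\big(d^{2-n}+\ell(x,y)\big)$, and $\int\ell(x,y)^r\,d\mu_\ve(y)\leq C_r$ for all $r\in[1,\infty)$;

(b) ${\mathcal R}(x,y)\geq c\log(1/\ve)$ if $d\leq2$;

(c) $|{\mathcal R}h(x)-{\mathcal R}h(y)|\leq C(\ve d)^\vartheta\|h\|_\infty$.
\end{Lemma}

\begin{proof}
The map $\pi$ is a rough isometry from $(M,\hat g)$ to $(S^2,\ve^{-2}\gamma)$ with uniform constants, and both spaces have uniformly bounded geometry. The volume of a ball of radius $r$ in $(M,\hat g)$ is comparable to ${\mathcal V}(r)=\min\{r^n,r^2,\ve^{-2}\}$, so volume doubling holds uniformly. The $L^2$ Poincar\'e inequality on balls is scale invariant, so it holds uniformly on $(S^2,\ve^{-2}\gamma)$. It is preserved by rough isometries between doubling manifolds of bounded geometry, with constants which depend only on these data \cite{CS}. So it holds uniformly on $(M,\hat g)$.

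By the theorem of Grigor'yan and Saloff-Coste \cite[Chapter 5]{SC}, these two properties imply that for all $s>0$ the heat kernel of $\hat g$ satisfies
$$\frac{c}{{\mathcal V}(\sqrt s)}e^{-Cd^2/s}\leq p_s(x,y)\leq\frac{C}{{\mathcal V}(\sqrt s)}e^{-cd^2/s},$$
$$|e^{s\Delta}h(x)-e^{s\Delta}h(y)|\leq C(d/\sqrt s)^\vartheta\|h\|_\infty .$$
We have
$${\mathcal R}(x,y)=\kappa\int_0^\infty e^{-\kappa\Lambda\ve^2s}p_s(x,y)\,ds .$$
The intervals $(0,1)$, $(1,\ve^{-2})$ and $(\ve^{-2},\infty)$ contribute at most $Cd^{2-n}$, $C\ell$ and $C$. If $d\leq2$ the second one contributes at least $c\log(1/\ve)$. Integrating the H\"older estimate against $\kappa\ve^2e^{-\kappa\Lambda\ve^2s}ds$ gives (c). Finally, $\ve(1+d)$ is bounded and $\mu_\ve\{y:\ve(1+d)\leq\varrho\}\leq C\varrho^2$ for all $\varrho>0$. This bounds the integrals of $\ell^r$.
\end{proof}

\begin{Proposition}\label{conv}
For $j$ large $H_\ve$ is positive definite, and $\|H_\ve^{-1}-\iota GE\|_{L^\infty\to L^\infty}\to0$ as $j\to\infty$, uniformly in $\tau$.
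\end{Proposition}

\begin{proof}
Consider a sequence with $j\to\infty$ and $\tau$ convergent, and functions $v_\ve$ such that $v_\ve$ and $h_\ve=H_\ve v_\ve$ are uniformly bounded. We claim that, along a subsequence, $Eh_\ve$ has a weak-$*$ limit $h$ and
\begin{equation}\label{claim}
\|v_\ve-\iota Gh\|_\infty\to0,
\end{equation}
where $G$ corresponds to the limit value of $\tau$.

Since $v_\ve={\mathcal R}(h_\ve+(\Lambda-V_\ve)v_\ve)$, Lemma \ref{kernel}(c) gives
$$|v_\ve(x)-v_\ve(y)|\leq C\big(d_\gamma(\pi x,\pi y)+\ve\big)^\vartheta .$$
By the Arzel\`a-Ascoli argument, along a subsequence $\|v_\ve-\iota v\|_\infty\to0$ for a continuous function $v$ on $S^2$. Let $\eta$ be smooth with compact support in $S^2-\{x_0\}$. Over its support $\Phi_\ve=\phi+O(\ve)$, the horizontal gradient of $\Phi_\ve$ is $O(\ve^2)$, and the gradient of $\iota\eta$ is horizontal and $O(\ve)$. As $\Delta_{\hat g}=\Phi_\ve^{-p}{\rm div}_{g_\ve}(\Phi_\ve^2\nabla\,\cdot\,)$, we obtain
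$$H_\ve(\iota\eta)=-\kappa^{-1}\phi^{2-p}\Delta_\gamma\eta+V\eta+O(\ve).$$
We pass to the limit in $\int v_\ve H_\ve(\iota\eta)\,d\mu_\ve=\int h_\ve\,\iota\eta\,d\mu_\ve$. Using (\ref{V}), we find that $(-\Delta_\gamma+f)v=h$ on $S^2-\{x_0\}$. Near $x_0$ the function $v-Gh$ is bounded and harmonic, so the singularity is removable and $v=Gh$. This proves (\ref{claim}).

The first eigenvalue of $H_\ve$ lies in $[-\Lambda,\Lambda]$. Applying (\ref{claim}) to first eigenfunctions with maximum $1$, we see that every limit of these eigenvalues is an eigenvalue of $-\Delta_\gamma+f$, and so is positive. Hence $H_\ve$ is positive definite for $j$ large. By (\ref{claim}) there is no sequence with $\|v_\ve\|_\infty=1$ and $\|h_\ve\|_\infty\to0$, so $H_\ve^{-1}$ is uniformly bounded. We can then apply (\ref{claim}) to $v_\ve=H_\ve^{-1}h_\ve$ for any bounded sequence $h_\ve$. By elliptic estimates on $S^2$ also $GEh_\ve\to Gh$ uniformly, and the proposition follows.
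\end{proof}

\subsection{A bound for all the solutions}
Since the exponent is critical on $M$, the second part of Lemma \ref{bound} is not available. We will use the following particular case of \cite[Theorem 2.1]{LZ}:

\vspace{.3cm}

{\it Theorem: Let $g$ be a smooth metric on the unit ball of $\re^n$, $n\geq3$, whose matrix has eigenvalues in $[1/2,2]$ and $C^8$ norm at most $\overline a$. Let $u>0$ solve $a_n^{-1}L_gu=n(n-2)u^q$, with $u(0)=\sup u\geq1$. There are positive constants $r_*$ and $C$, depending only on $n$ and $\overline a$, such that
$$u(0)\,u(x)\leq C|x|^{2-n}\ \mbox{ for }0<|x|\leq r_*,\quad\mbox{if }n\leq9,$$
$$|W_g(0)|\leq Cu(0)^{-2/(n-2)},\quad\mbox{if }n\geq10 .$$}

\vspace{.1cm}

In Schoen's approach to compactness, blow-up in low dimensions is excluded by the positivity of the regular part of the Green function. Here that part is not only positive but large, by Lemma \ref{kernel}(b), and we will not need the positive mass theorem.

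\begin{Proposition}\label{apriori}
There is a constant $C$ such that, for $j$ large and all $\tau$, every positive solution of $H_\ve v=v^q$ satisfies $v\leq C$.
\end{Proposition}

\begin{proof}
We have
\begin{equation}\label{rep}
v={\mathcal R}\big(v^q+(\Lambda-V_\ve)v\big).
\end{equation}
The function $u=\big(\frac{\kappa\ve^2}{n(n-2)}\big)^{1/(q-1)}v$ solves $a_n^{-1}L_{\hat g}u=n(n-2)u^q$. We first show that $u$ is uniformly bounded.

Let $U=u(x)$ be the maximum of $u$ and suppose that it is large. Since the geometry is uniformly bounded, the theorem of Li and Zhang applies, after a fixed rescaling, in a ball of fixed radius around $x$. If $n\geq10$ it bounds $U$, because $|W_{\hat g}|\geq c$. If $n\leq9$ it gives a point $y$ with $d(x,y)\leq1$ and $U\,u(y)\leq C$.

At the scale $U^{-2/(n-2)}$ the function $u/U$ is bounded and has bounded Laplacian. By gradient estimates, $u\geq U/2$ on the ball of radius $cU^{-2/(n-2)}$ around $x$. Hence $\int_{B(x,1)}u^qdv_{\hat g}\geq cU^{q-p}=c/U$. From (\ref{rep}) and Lemma \ref{kernel}(b) we get
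$$u(y)\geq\frac{n(n-2)}{\kappa}\int_M{\mathcal R}(y,z)u(z)^q\,dv_{\hat g}(z)\geq\frac{c\log(1/\ve)}{U}.$$
For $\ve$ small this contradicts $U\,u(y)\leq C$. So $u\leq C$ in all dimensions.

It follows that $|\Delta_{\hat g}v|\leq Cv$. By the Harnack inequality the values of $v$ on any unit ball are comparable, so
$$\int_{B(x,1)}d(x,y)^{2-n}(v^q+v)\,d\mu_\ve(y)\leq C\int_{B(x,1)}(v^q+v)\,d\mu_\ve .$$
Then (\ref{rep}) and Lemma \ref{kernel}(a) give, for every $x\in M$,
\begin{equation}\label{log}
v(x)\leq C\int_M\ell(x,y)\big(v(y)^q+1\big)d\mu_\ve(y).
\end{equation}
Since $G1>0$, Proposition \ref{conv} shows that $H_\ve^{-1}1\geq c>0$. By the first part of Lemma \ref{bound}, $\int v^qd\mu_\ve\leq C$. The kernel $\ell$ is bounded in $L^{2q}(\mu_\ve)$ in each variable, so (\ref{log}) and Minkowski's inequality bound $v$ in $L^{2q}(\mu_\ve)$. Then (\ref{log}) and the Cauchy-Schwarz inequality bound $v$ in $L^\infty$.
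\end{proof}

\begin{proof}[Proof of Theorem \ref{TM}]
The path $G$ has type $(Q,k)$ by Theorem \ref{TS}. For $j$ large the operators $H_\ve$ are positive definite, so the nonzero states of $H_\ve^{-1}$ are the positive solutions of $H_\ve v=v^q$. Let $C$ be the constant of Proposition \ref{apriori} and let $\delta$ be given by Corollary \ref{path}. By Proposition \ref{conv} we can fix $j$ so that $H_\ve^{-1}$ is $\delta$-close to $G$ for every $\tau$. The metrics $g_\tau=\hat g$ are smooth in $\tau$, so the path $H_\ve^{-1}$ is norm continuous. It therefore has type $(Q,k)$, and so does the path of Yamabe equations of the $g_\tau$.
\end{proof}

As we saw in Subsection 2.2, this completes the proof of Theorems \ref{T1} and \ref{T2}.

\begin{Remark}\label{iso}
{\rm The metrics in Theorem \ref{T1} can be taken pairwise non-isometric. For $\tau=1$ the nonzero states of (\ref{graph}) are nondegenerate critical points of $\frac12\langle Aw,w\rangle-\frac1p\sum\mu_iw_i^p$, with critical values $\frac1n\sum\mu_iw_i^p$. The derivative of such a value with respect to $d_i$ is $w_i^2/2$, so different states have different gradients. A small generic change of the $d_i$ therefore makes the values distinct, and by Lemma \ref{bound} and Corollary \ref{path} it preserves the type. In each later approximation the states converge uniformly and the projected measures converge weakly, so the integrals of the $p$-th powers of the states remain distinct. Thus the metrics $v^{p-2}\hat g$ have the same scalar curvature and different volumes, and their unit volume rescalings have different scalar curvatures.}
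\end{Remark}

\end{document}
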